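# Finite-time blow-up for the Calogero–Moser derivative NLS: classification, multi-bubbles and exotic rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-energy solution of the Calogero–Moser derivative NLS on the line that blows up in finite time is given, near the blow-up time, by an explicit dressing of a regular solution. Its bubbles concentrate at distinct points, at scales $o((T-t)^{3/2})$. We use the formula to construct chiral Schwartz solutions with any number $N$ of bubbles, mass arbitrarily close to $2\pi N$, and independently prescribed points, velocities, phases and rates $(T-t)^{2k_j}$. We also construct chiral solutions with any rate $(T-t)^\nu$, $\nu>3/2$, and chiral Schwartz solutions that concentrate faster than every power.

## 1. Introduction

Let $\Pi$ be the Fourier multiplier $\mathbf 1_{\xi>0}$. We study the Calogero–Moser derivative NLS
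$$u_t=iu_{xx}+2u\,\partial_x\Pi(|u|^2),\qquad x\in\mathbb R. \tag{1.1}$$
A *solution* is a distributional solution in $C(I;H^1(\mathbb R))$. Its mass is $M(u)=\int|u|^2$. It is *chiral* if it takes values in $L^2_+=\Pi L^2$. We write $\mathcal S_+=\mathcal S\cap L^2_+$.

We put the blow-up time at $t=0$. Thus a solution on $[t_0,0)$ *blows up* if it does not extend to $[t_0,0]$.

The ground state is $\mathcal R=\sqrt2/(x+i)$, of mass $2\pi$. Its modulations are
$$R_{\zeta,y}(x)=\frac{\zeta}{x-y+i\lambda}=\frac{e^{i\arg\zeta}}{\sqrt\lambda}\,\mathcal R\Big(\frac{x-y}{\lambda}\Big),\qquad \lambda=\tfrac12|\zeta|^2 .$$
Blow-up with $N$ bubbles, of scales $\lambda_j=|\zeta_j|^2/2\to0$, means
$$u(t)-\sum_{j=1}^N R_{\zeta_j(t),y_j(t)}\longrightarrow w_0\quad\text{in }L^2\text{ as }t\uparrow0. \tag{1.2}$$

### Previous results

- Gérard and Lenzmann [GL] proved global existence for chiral solutions with $M\le2\pi$.
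- Kim, Kim and Kwon [KKK] constructed blow-up solutions in $\mathcal S_+$ with $M<2\pi+\varepsilon$, one bubble, and $\lambda\sim t^2$.
- Jeong and Kim [JK] constructed smooth one-bubble solutions with $\lambda\sim t^{2k}$, outside the chiral class.
- Kim and Kwon [KK] proved that every blow-up solution satisfies (1.2), with convergent $y_j$ and $\lambda_j\lesssim|t|$. A conditional version in $L^2_+$ is in [TZ].
- Jeong, Kim, Kim and Kwon [JKKK] classified one-bubble rates. They proved $\lambda\lesssim|t|^{3/2}$. For $H^{2L+1}$ data they proved that either $\lambda\sim t^{2k}$ with $k\le L$, or $\lambda\lesssim|t|^{2L+3/2}$.
- On the torus, Chen and Lenzmann [CL] classified blow-up for finite-gap data and constructed symmetric multi-bubbles with rate $t^2$. They also announce explicit rational blow-up data on the line. I know that work only from the announcement.

The introduction of [JKKK] lists as open the treatment of multi-bubble blow-up, chiral solutions with rate $t^{2k}$ for $k\ge2$, a continuum of rates, and the existence of smooth solutions with a super-polynomial rate. We address all four.

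### New results

**Theorem 1.** Let $\varepsilon>0$. In each of the following cases there is a chiral solution $u$ on some interval $[-\tau,0)$, with $2\pi N<M(u)<2\pi N+\varepsilon$, that blows up and satisfies (1.2).

**(a)** Given $N\ge1$, distinct $x_1,\dots,x_N\in\mathbb R$, numbers $p_j\in\mathbb R$ and $c_j\in\mathbb C\setminus\{0\}$, and integers $k_j\ge1$, we can have $u(t)\in\mathcal S_+$ and
$$\zeta_j(t)=c_j|t|^{k_j}(1+O(t)),\qquad y_j(t)=x_j+2p_jt+o(t).$$

**(b)** Given real $\nu>3/2$ and $\ell>0$, we can have $N=1$, $\lambda_1(t)=(\ell+o(1))|t|^\nu$, and $u(t)\in H^k$ for every integer $k<\nu-\frac12$.

**(c)** We can have $N=1$, $u(t)\in\mathcal S_+$, and $\lambda_1(t)=O(|t|^n)$ for every $n$.

The main theorem of [KKK] is the case $N=k_1=1$ of (a).

Theorem 1 comes from a formula for all blow-up solutions. For scalar or row-vector functions put $[g|f]=\Pi(g^*f)$.

*Terminal data* consist of $w_0\in H^1(\mathbb R)$, distinct zeros $x_1,\dots,x_N$ of $w_0$ with $N\ge1$, and real numbers $p_1,\dots,p_N$. Let $w$ be the solution near $t=0$ with $w(0)=w_0$. Let $F=(f_1,\dots,f_N)$ solve the linear problem (see Lemma 3)
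$$\partial_tf_j=i\partial_x^2f_j+2w\,\partial_x[w|f_j],\qquad f_j(0)=\frac{-iw_0}{x-x_j}.$$
Here $f_j(0)\in L^2$ by Hardy's inequality. Put
$$X=\operatorname{diag}(x_j),\qquad A_{jj}=p_j,\qquad A_{jk}=\frac{-i}{x_j-x_k}\ \ (j\ne k),\qquad \mathbf 1=(1,\dots,1)^T,$$
and define
$$G=2tF,\qquad S=x-X-2tA+i[G|G],\qquad m=\mathbf 1-i[G|w], \tag{1.3}$$
$$u=w+GS^{-1}m. \tag{1.4}$$
A time $t\neq0$ is *regular* if $\det S(t,x)\ne0$ for all real $x$. The terminal data are *admissible* if all $t<0$ near $0$ are regular.

**Theorem 2.**

**(i)** For admissible terminal data, (1.4) is a solution on some $[-\tau,0)$. It has mass $M(w_0)+2\pi N$, blows up, and satisfies (1.2) with
$$y_j(t)=x_j+2p_jt+o(t),\qquad \lambda_j(t)=o(|t|^{3/2}).$$

**(ii)** Conversely, every solution that blows up at $t=0$, chiral or not, is given near $t=0$ by (1.4) for admissible terminal data. These data are unique up to relabelling. In particular, different bubbles concentrate at different points, and $w_0$ belongs to $H^1$ and vanishes at those points.

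**(iii)** The solution $u$ is chiral, respectively Schwartz, if and only if $w_0$ is. In the Schwartz case $y_j$ and $\zeta_j$ are smooth up to $t=0$. Hence each bubble has either a rate $t^{2k_j}$ with convergent phase, or a super-polynomial rate.

Together, the theorems show that the exponents $\nu$ for which $\lambda\sim|t|^\nu$ occurs at finite energy are exactly those in $(3/2,\infty)$. Admissibility is not automatic, as $w_0=0$ shows. Proposition 6 reduces it to the non-vanishing of $N$ scalar functions of time.

**Sources of ideas.** We use the Lax pair of [GL] in the form given in [KLV, KKK]. The operator $x-2tL$ underlies the explicit formulas of [G, KLV], and its eigenvalues play the role of the unimodular eigenvalues in [CL]. The identity $|\langle u,\varphi\rangle|=1$ in Section 5 is a version of one in [GL]. Formula (1.4) is a transformation of binary Darboux type [MS], and $X+2tA$ is the matrix that solves the classical Calogero–Moser system [OP]. Constructing blow-up from prescribed radiation is in the spirit of [BW, JLR].

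The only result about (1.1) that we quote is local existence [MP, GL, CFL]:

> **(LE)** For $s\ge1$ and $B>0$ there are $\tau,C>0$ such that each datum of $H^s$ norm at most $B$ has a solution in $C([-\tau,\tau];H^s)$ of norm at most $C$. This solution is chiral if the datum is.

## 2. The linear flow

Write $D=-i\partial_x$ and $\Box=\partial_t-i\partial_x^2$, so that $\Box(ab)=(\Box a)b+a\Box b-2ia_xb_x$. We use $\langle f,g\rangle=\frac1{2\pi}\int f\bar g$ and its norm $\|\cdot\|$.

The bracket extends holomorphically to the upper half-plane $\mathbb C_+$:
$$[g|f](z)=-i\langle(x-z)^{-1}f,g\rangle,\qquad z[g|f](z)\to i\langle f,g\rangle\quad(z\to i\infty).$$
On $\mathbb R$ we have
$$[g|f]+[f|g]^*=g^*f,\qquad x[g|f]=[g|xf]+i\langle f,g\rangle. \tag{2.1}$$
The Lax operators are $L_vf=Df-v[v|f]$ and $P_vf=if_{xx}+2v\partial_x[v|f]$. By (2.1),
$$(xL_v-L_vx)f=if-i\langle f,v\rangle v. \tag{2.2}$$

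For Schwartz $v,f,g$ we have
$$D[g|f]=[g|L_vf]-[L_vg|f]+[g|v][v|f]. \tag{2.3}$$
If also $f_t=P_vf$ and $g_t=P_vg$, then
$$\Box[g|f]=-2\partial_x[L_vg|f]+2[g|v]\,\partial_x[v|f]. \tag{2.4}$$
To check these, put $a=\bar gv$ and $b=\bar vf$, and let subscripts $\pm$ denote positive and negative frequency parts. Then
$$\bar gL_vf=-i\bar gf_x-ab_+,\qquad \overline{L_vg}\,f=i\bar g_xf-a_-b,$$
$$\Box(\bar gf)=-2i(\bar g_xf)_x+2ab_+'+2a_-'b.$$
Now use $\Pi(ab_+-a_-b)=a_+b_+$ and $\Pi(ab_+'+a_-'b)=a_+b_+'+\partial_x\Pi(a_-b)$.

Let $v\in H^1$. Then $L_v-D$ is bounded and symmetric, so $L_v$ is self-adjoint on $H^1$. For $t\ne0$, the operator $J=x-2tL_v$ is self-adjoint on $e^{ix^2/4t}H^1$. For $t=0$ it is multiplication by $x$. The space $\mathcal S$ is a core for all these operators.

For $t\ne0$, a function $g\in L^2$ lies in $\operatorname{dom}J$ exactly when $g^\sharp:=2tg_x-ixg\in L^2$, and then
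$$g^\sharp=-iJg+2it\,v[v|g],\qquad 2|t|\,\big|\partial_x|g|\big|\le|g^\sharp|. \tag{2.5}$$
For $f,g\in\operatorname{dom}J$, the product rule, (2.1) and density give
$$\begin{aligned}
2t\partial_x[g|f]&=[g^\sharp|f]+[g|f^\sharp],\\
2t\partial_x[v|g]&=2t[v_x|g]+[v|g^\sharp]+ix[v|g]+\langle g,v\rangle,\\
2t\partial_x[g|v]&=2t[g|v_x]+[g^\sharp|v]-ix[g|v]-\langle v,g\rangle .
\end{aligned}\tag{2.6}$$
Thus $g\in L^\infty$, and $[g|f]$, $\langle x\rangle^{-1}[v|g]$, $\langle x\rangle^{-1}[g|v]$ lie in $H^1$. These objects depend continuously on $t\neq0$, on $v\in H^1$, and on $f,g,Jf,Jg\in L^2$. For $0<|t|\le1$, the inequality $\|h\|_\infty^2\lesssim\|h\|\|h_x\|$ gives
$$\|\langle x\rangle^{-1}[v|g]\|_\infty+\|\langle x\rangle^{-1}[g|v]\|_\infty\le C|t|^{-1/2}, \tag{2.7}$$
where $C$ depends only on $\|v\|_{H^1}$, $\|g\|$ and $\|Jg\|$. Also, by density, (2.3) becomes
$$2tD[g|f]=[Jg|f]-[g|Jf]+2t[g|v][v|f]. \tag{2.8}$$

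**Lemma 3.** Let $w$ be a solution on $I$. There is a strongly continuous unitary propagator $U(t,s)$ on $L^2$ whose orbits solve $h_t=P_wh$. Call these orbits *waves*. Then $w$ is a wave, and the following hold.

**(a)** $U(t,s)$ conjugates $L_{w(s)}$ to $L_{w(t)}$. For every $T\in\mathbb R$ it conjugates $x-2(s-T)L_{w(s)}$ to $x-2(t-T)L_{w(t)}$.

**(b)** Let $J=x-2tL_{w(t)}$. If $g,h$ are waves and $g\in\operatorname{dom}J$, then for $t\ne0$, in distributions,
$$t\Box[g|h]=\partial_x\big([Jg|h]-x[g|h]\big)+2t[g|w]\,\partial_x[w|h]. \tag{2.9}$$

**(c)** If $w(s)\in H^k$ for an integer $k\ge1$, then $w(t)\in H^k$ and $U$ preserves $H^j$ for integers $0\le j\le k$. If $w(s)$ and $h(s)$ are Schwartz, then $w,h\in C^\infty(I;\mathcal S)$. If they are chiral, they remain chiral.

**(d)** A solution is determined by its value at one time.

*Proof.* We may take $I$ compact. Mollify and cut off $w$ in $x$ to get $v_n\in C^1(I;C_c^\infty)$ with $v_n\to w$ in $C(I;H^1)$. Since $\Box w\in C(I;L^2)$, the errors $E_n=\partial_tv_n-P_{v_n}v_n$ tend to $0$ in $C(I;L^2)$.

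The operator $P_{v_n}$ is skew-symmetric, and its commutator with $\partial_x^k$ maps $H^k$ to $L^2$. The energy method therefore gives a unitary propagator $U_n$ that preserves each $H^k$. It preserves $\mathcal S$, because $P_{v_n}h-ih_{xx}$ has compact support.

Let $h$ be a Schwartz orbit of $U_n$, and drop the index $n$. By (2.4) and the product rule,
$$\Box(L_vh)=2v\,\partial_x\big(D[v|h]+[L_vv|h]-[v|v][v|h]\big)-E[v|h]-v[E|h].$$
With (2.3) and (2.1) this gives
$$(\partial_t-P_v)L_vh=-E[v|h]-v[E|h],\qquad(\partial_t-P_v)(xh)=2L_vh. \tag{2.10}$$
The first right-hand side is $O(\|E\|\|h\|_{H^1})$ in $L^2$. By Gronwall's inequality the $U_n$ are uniformly bounded on $H^1$.

We have $\|(P_{v_n}-P_{v_l})h\|\lesssim\|v_n-v_l\|_{H^1}\|h\|_{H^1}$. By Duhamel's formula, $U_n(t,s)$ converges strongly, uniformly in $t,s$, to a unitary propagator $U$. The same estimate shows that $w$ is a wave.

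Since $L_{v_n}-L_w\to0$ in operator norm, (2.10) and closedness give (a) on the core $\mathcal S$, and hence in general. For Schwartz orbits of $U_n$, (2.9) is a rewriting of (2.4). The continuity noted after (2.6) lets us pass to the limit in $n$ and then in the data. This proves (b).

If $w\in H^{k-1}$ with $k\ge2$, then $\operatorname{dom}L_w^j=H^j$ for $j\le k$, with equivalent norms. So (a) and induction on $k$ give the Sobolev statements in (c), with locally uniform bounds. For Schwartz data, $w$ solves a linear Schrödinger equation with a potential in $\bigcap_kH^k$, so it stays Schwartz. Then $\Box h=2w\partial_x[w|h]$ is Schwartz, and so is $h$.

For (d), take $T=t$ in (a). It shows that $|w(t)|^2dx/2\pi$ is the spectral measure of $x+2(t-s)L_{w(s)}$ in the vector $w(s)$. Two solutions that agree at time $s$ thus have the same modulus. Their difference $d$ solves $\Box d=Wd$ with $W\in C(I;L^2)$. Duhamel's formula and the dispersive estimate give
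$$\|d(t)\|+\|d(t)\|_\infty\lesssim\Big|\int_s^t(1+|t-t'|^{-1/2})(\|d(t')\|+\|d(t')\|_\infty)\,dt'\Big|,$$
so $d=0$.

Finally, chirality of $w$ follows from (LE) and (d). Then $\Box h$ has spectrum in $[0,\infty)$, so $h$ stays chiral. ∎

Weak convergence of measures will mean convergence against bounded continuous functions. Suppose finite measures $\mu_t$ converge weakly to an atomless measure as $t\uparrow t_2$. Then, by tightness, for each $\epsilon>0$ there is $\delta>0$ such that
$$\mu_t(I')\le\epsilon\quad\text{for all intervals }|I'|\le\delta\text{ and all }t\in(t_2-\delta,t_2). \tag{2.11}$$

**Lemma 4.** Let $w$ be a solution on $[t_1,t_2)$ with $t_2<\infty$. If $|w(t)|^2dx$ converges weakly to an atomless measure as $t\uparrow t_2$, then $w$ extends past $t_2$.

*Proof.* Sum the Gagliardo–Nirenberg inequality over intervals of length $\delta$ and use (2.11). This gives $\|w\|_{L^6}^6\lesssim\epsilon^2(\|w_x\|^2+\delta^{-2}\|w\|^2)$. Also $\|w_x\|\le\|L_ww\|+C\|w\|_{L^6}^3$, and $\|w\|$ and $\|L_ww\|$ are constant by Lemma 3. For small $\epsilon$ we get an $H^1$ bound, and (LE) applies. ∎

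## 3. The dressing formula

Fix $X$ and $A$ as in Section 1. Then $A=A^*$ and $[X,A]=i(1-\mathbf 1\mathbf 1^*)$.

A *dressing pair* is a solution $w$ together with a row $F$ of $N$ waves in $\operatorname{dom}J$ such that
$$JF=FX-iw\mathbf 1^*,\qquad J=x-2tL_w. \tag{3.1}$$
By Lemma 3(a), (3.1) holds at all times if it holds at one time. At $t=0$ it says that $f_j=-iw/(x-x_j)$. So terminal data correspond exactly to dressing pairs defined near $t=0$.

Define $G,S,m,u$ by (1.3)–(1.4), and put
$$K=[G|G],\qquad r=\mathbf 1^*-i[w|G],\qquad q=S^{-1}m,\qquad Y=(x-X)/t.$$

**Proposition 5.** For a dressing pair, the regular times form an open set. On this set $u$ is a solution, and $\|u\|^2=\|w\|^2+N$. The row $\Phi=(\varphi_j)=GS^{-1}$ satisfies
$$(x-2tL_u)\Phi=\Phi X,\qquad\langle\varphi_j,u\rangle=1,\qquad[\Phi|\Phi]=iS^{-1}, \tag{3.2}$$
$$[w|w]=[u|u]-[u|\Phi][\Phi|\Phi]^{-1}[\Phi|u]. \tag{3.3}$$
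If the pair comes from terminal data and $w_0$ is chiral, Schwartz, or in $H^k$ for an integer $k$, then so is $u(t)$.

*Proof.* **Step 1: differential identities.** Let $V=\partial_x[w|w]$. We claim that, for $t\neq0$,
$$G_x=\tfrac i2GY-wr,\qquad S_x=mr-\tfrac i2[Y,S], \tag{3.4}$$
$$\Box G=G/t+2iwr_x,\qquad\Box m=-Ym_x+2Vm,\qquad\Box S=S/t-YS_x-2imr_x. \tag{3.5}$$

By (2.5), the equation for $G_x$ is equivalent to (3.1). Inserting (3.1) in (2.8) gives
$$-iK_x=\tfrac1{2t}[X,K]+\mathbf 1\mathbf 1^*-mr.$$
With the value of $[X,A]$, this is the equation for $S_x$.

The equation for $\Box G$ holds because $F$ consists of waves. For a wave $h$, (2.9) and (3.1) give
$$\Box[G|h]=-Y\partial_x[G|h]+2im\,\partial_x[w|h].$$
Taking $h=w$ and $h=F$ gives the other two equations in (3.5).

**Step 2: function spaces.** By Section 2, the following hold with continuous dependence on $t\neq0$:
$$G\in L^2\cap L^\infty,\qquad K,\ \langle x\rangle^{-1}m,\ \langle x\rangle^{-1}r\in H^1,\qquad m-\mathbf 1,\ r-\mathbf 1^*\in L^2.$$
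In particular $S-x$ is continuous in $t$ with values in $L^\infty$, so the regular times form an open set. On that set $(x+i)S^{-1}\in1+H^1$. Hence $q\in H^1$, and $xq=m-(S-x)q\in\mathbf 1+L^2$. Therefore
$$u_x=w_x+\tfrac i2GYq-wrq+Gq_x \tag{3.6}$$
lies in $L^2$, and $u$ is continuous in $H^1$.

Suppose $w_0\in H^k$ with $k\ge2$. Then $F(0)\in H^{k-1}$ by Hardy's inequality, so $w\in H^k$ and $F,JF\in H^{k-1}$ at all times. Reading (2.5), (2.6) and (3.6) in the algebra $H^{k-1}$ gives $q\in H^k$ and $u\in H^k$. If $w_0$ is Schwartz, then $w$ and $G$ are Schwartz, and so is $u=w+Gq$.

**Step 3: brackets.** In $\mathbb C_+$ we have $\operatorname{Re}K\ge0$, so $\operatorname{Im}S(z)\ge\operatorname{Im}z$. At a regular time $(z+i)S(z)^{-1}$ is therefore bounded and holomorphic. So $S^{-1}$, $q$, $rS^{-1}$ and $rq$ have entries in $L^2_+$. In particular $u$ is chiral if $w$ and $G$ are.

By (2.1), $S-S^*=iG^*G$ and $r=m^*-i\bar wG$ on $\mathbb R$. It follows that
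$$|u|^2=|w|^2+irq+\overline{irq},\qquad\Phi^*\Phi=iS^{-1}+(iS^{-1})^*,\qquad\bar u\Phi=irS^{-1}+(iq)^*.$$
Applying $\Pi$ gives
$$[u|u]=[w|w]+irq,\qquad[\Phi|\Phi]=iS^{-1},\qquad[u|\Phi]=irS^{-1},\qquad[\Phi|u]=iq.$$
This proves (3.3). Letting $z\to i\infty$ gives the mass formula and $\langle\varphi_j,u\rangle=1$. By (3.4),
$$\Phi_x=\tfrac i2\Phi Y-urS^{-1}=\tfrac i2\Phi Y+iu[u|\Phi],$$
which by (2.5) is the eigenvalue equation in (3.2).

**Step 4: the equation.** By (3.5), the functions $G,S,m$ belong to $C_tH^1_{\rm loc}\cap C^1_tH^{-1}_{\rm loc}$. The product and chain rules hold in this class, by mollification. From $Sq=m$ we get $S\Box q=\Box m-(\Box S)q+2iS_xq_x$. Inserting (3.4) and (3.5) yields
$$\Box q=2\big(V+i(rq)_x\big)q-q/t-Yq_x.$$
Hence
$$\Box u=2Vw+(\Box G)q+G\Box q-2iG_xq_x=2\big(V+i(rq)_x\big)(w+Gq)=2u\,\partial_x[u|u].\qquad∎$$

## 4. Extracting the bubbles

**Proposition 6.** For any terminal data there are functions $y_j(t)=x_j+2p_jt+o(t)$ and $\zeta_j(t)$, defined for small $t$, with the following properties.

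1. A small $t\ne0$ is regular if and only if every $\zeta_j(t)$ is nonzero.
2. The limit (1.2) holds as $t\to0$ through regular times.
3. We have $\|G\|_\infty=o(|t|^{1/2})$ and
$$\zeta_j=G_j(t,y_j)+O\Big(|t|\sum_{l\ne j}|G_l(t,y_j)|\Big). \tag{4.1}$$
4. If $w_0\in\mathcal S$, then $y_j$ and $\zeta_j$ are smooth near $t=0$.

*Proof.* Since $F$ is continuous in $L^2$, we have $\|G\|_{L^2(I')}=o(t)$ uniformly over intervals $I'$ of length $|t|$. By (2.5), $\partial_x|G_l|$ is bounded in $L^2$. Hence
$$\sup_{I'}|G|^2\lesssim|t|^{-1}\|G\|^2_{L^2(I')}+\|G\|_{L^2(I')}=o(t).$$
It follows that $\|K\|=o(|t|^{3/2})$, and (2.6) gives $\|K_x\|=o(|t|^{1/2})$. Thus $\|K\|_\infty=o(t)$.

By (2.7), $m\to\mathbf 1$ and $r\to\mathbf 1^*$ locally uniformly. Since $iF(0)(x-X)=w_0\mathbf 1^*$, we also have
$$G_x=iF(x-X)-wr\to0\quad\text{in }L^2_{\rm loc}.$$

Fix disjoint compact intervals $I_j$ centred at $x_j$. For small $t$, the matrix $S$ is invertible outside their union. On $I_j$, let a hat denote deletion of the $j$-th row and column, or of the $j$-th entry. Then $\hat S$ has a bounded inverse there. So there are a unique column $v$, row $\tilde v$ and scalar $\sigma$ with
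$$v_j=\tilde v_j=1,\qquad Sv=\sigma\mathbf e_j,\qquad\tilde vS=\sigma\mathbf e_j^*.$$
We have $v=\mathbf e_j+O(t)$, $\tilde v=\mathbf e_j^*+O(t)$ and $\sigma=x-x_j-2p_jt+o(t)$, uniformly on $I_j$. Also $v_x$ is bounded in $L^2(I_j)$, so $(Gv)_x\to0$ in $L^2(I_j)$.

Since $\sigma=\tilde vSv=v^*Sv$ and $\tilde v[Y,S]v=0$, (3.4) and $S-S^*=iG^*G$ give
$$\sigma_x=\tilde vS_xv=(\tilde vm)(rv)=1+o(1),\qquad\operatorname{Im}\sigma=\tfrac12|Gv|^2.$$
Let $y_j$ be the unique zero of $\operatorname{Re}\sigma$ in $I_j$, and set $\zeta_j=(Gv)(t,y_j)$. Then $\sigma(y_j)=i\lambda_j$. Assertion 1 follows from $\det S=\sigma\det\hat S$. Assertion 3 is clear, and assertion 4 follows from the implicit function theorem.

At regular times the Schur complement formula gives, on $I_j$,
$$u=w+\hat G\hat S^{-1}\hat m+\frac{(Gv)(\tilde vm)}{\sigma}.$$
The first two terms are bounded. Fix $\Lambda>0$. On $\{|x-y_j|\le\Lambda\lambda_j\}$ we have
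$$Gv=\zeta_j+o(\lambda_j^{1/2}),\qquad\sigma=(x-y_j+i\lambda_j)(1+o(1)).$$
So $u-R_{\zeta_j,y_j}\to0$ in $L^2$ of this set. On a compact set containing no $x_j$, we have $u\to w_0$ uniformly.

Take $\Lambda$ and the compact set large. In the limit, these disjoint sets carry all but an arbitrarily small part of $M(w_0)+2\pi N=M(u)$. So the mass of $u$ elsewhere is arbitrarily small. The same is true of $w_0+\sum R_{\zeta_j,y_j}$, and (1.2) follows. ∎

This proves Theorem 2(i), except that so far we have only $\lambda_j=o(t)$. Section 6 improves this bound.

The terminal data are determined by $u$. Indeed, $w_0$ is the weak limit of $u(t)$, the $x_j$ are the concentration points, and the mass concentrating at $x_j$ lies within $o(t)$ of $x_j+2p_jt$.

## 5. Every blow-up solution is a dressing

Let $u$ be a solution on $[t_0,0)$ that blows up. In this section $L=L_u$, $J=x-2tL_u$, and waves are those of $u$. The operators $J(t)$ are unitarily equivalent by Lemma 3.

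The propagator conjugates multiplication by $x$ at time $t$ to $x+2(t-t_0)L_{u(t_0)}$. As $t\uparrow0$, this operator converges to $J(t_0)$ on the common core $\mathcal S$, hence in the strong resolvent sense. So for waves $g,h$ and $z\in\mathbb C_+$,
$$[g|h](t,z)\to-i\langle(J-z)^{-1}h,g\rangle\qquad(t\uparrow0). \tag{5.1}$$
In particular, $|h(t)|^2dx/2\pi$ converges weakly to the spectral measure of $J$ in $h$. By Lemma 4, $J$ has an eigenvalue.

### Step 1: the eigenfunctions

Fix $t<0$, and let $J\varphi=x_*\varphi$ with $\|\varphi\|=1$. Evaluate (2.8) with $f=g=\varphi$ at $z=i/\epsilon$. With $b=(1+i\epsilon x)^{-1}$, this gives
$$\langle b^2\varphi,\varphi\rangle=\langle bu,\varphi\rangle\langle b\varphi,u\rangle. \tag{5.2}$$
Letting $\epsilon\to0$ gives $|\langle u,\varphi\rangle|=1$. No eigenvector is orthogonal to $u$, so all eigenvalues are simple. By Bessel's inequality there are finitely many, say $x_1,\dots,x_N$. Choose unit eigenfunctions $\varphi_j$ that are waves, with $\langle u,\varphi_j\rangle=1$.

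We claim that $x\varphi\in L^2$ for $\varphi=\varphi_j$. Put $s_+=\langle xb\varphi,u\rangle$ and $s_-=\langle x\bar b\varphi,u\rangle$. The right side of (5.2) equals $(1-i\epsilon\bar s_-)(1-i\epsilon s_+)$. Since $\operatorname{Re}(1-b^2)\ge\epsilon^2x^2|b|^2$, we obtain
$$\|xb\varphi\|^2\le\epsilon^{-1}|s_+-s_-|+|s_+||s_-|.$$
By (2.2), the commutator $[b,L]=\epsilon\, b\,(1-\langle\cdot,u\rangle u)\,b$ has norm $O(\epsilon)$. Also $b\varphi\in H^1$ and
$$xb\varphi=x_jb\varphi+2tL(b\varphi)+2t[b,L]\varphi.$$
Therefore $s_+=\langle b\varphi,x_ju+2tLu\rangle+O(\epsilon)$. The same formula holds for $s_-$ with $\bar b$ in place of $b$. As $|b-\bar b|\le2\epsilon|xb|$, we get $\|xb\varphi\|^2\lesssim1+\|xb\varphi\|$ uniformly in $\epsilon$. This proves the claim, and (2.5) then gives $\varphi\in H^1$.

By Lemma 3(a), $\|L\varphi_j\|$ and the Hermitian matrix $A_{jk}=\langle L\varphi_k,\varphi_j\rangle$ are constant in time. The weak form of (2.2), with $x\varphi_j=x_j\varphi_j+2tL\varphi_j$, gives
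$$(x_j-x_k)A_{jk}=i(\delta_{jk}-1).$$
So $A$ has the form in Section 1, with $p_j=A_{jj}$.

Put
$$\Phi=(\varphi_j),\qquad\Gamma=[\Phi|\Phi],\qquad\alpha=[\Phi|u],\qquad\beta=[u|\Phi],\qquad u^\perp=u-\Phi\mathbf 1.$$
The wave $u^\perp$ is orthogonal to all eigenfunctions. Its spectral measure is therefore atomless, and has mass $\|u\|^2-N$.

### Step 2: $\Gamma(t,x)$ is invertible for all real $x$ when $t$ is near $0$

Suppose $\Gamma(t,y)c=0$ with $y\in\mathbb R$ and $c\ne0$. Put $f=\Phi c$. By (2.1), $f(y)=0$, so $\psi=f/(x-y)\in L^2$. Normalize $c$ so that $\|\psi\|=1$.

We have $(x-y\pm i\epsilon)^{-1}f\to\psi$ in $L^2$. Hence $\langle\psi,\varphi_j\rangle=i(\Gamma(y)c)_j=0$ for all $j$, and in particular $\psi\perp Jf$. Evaluate (2.8) with $g=f$ at $y+i\epsilon$ and let $\epsilon\to0$. The result is $|\langle\psi,u\rangle|=1$.

Next,
$$c_j=\langle\psi,(x-y)\varphi_j\rangle=2t\langle\psi,L\varphi_j\rangle=O(t),$$
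so $\|(x-y)\psi\|=|c|=O(t)$. Consequently
$$1=|\langle\psi,u^\perp\rangle|\le\|u^\perp\mathbf 1_{\{|x-y|\le|t|^{1/2}\}}\|+O(|t|^{1/2}).$$
By (2.11), the right side tends to $0$ as $t\uparrow0$, uniformly in $y$. So there is $t_1<0$ such that $\Gamma$ is invertible on $[t_1,0)\times\mathbb R$. It is also invertible in $\mathbb C_+$, where its real part is positive definite.

### Step 3: undressing at a fixed time $t\in[t_1,0)$

Define
$$w=u-\Phi\Gamma^{-1}\alpha,\qquad G=i\Phi\Gamma^{-1},\qquad H=\begin{pmatrix}\Gamma^{-1}&-\Gamma^{-1}\alpha\\ \beta\Gamma^{-1}&[u|u]-\beta\Gamma^{-1}\alpha\end{pmatrix}.$$
The matrix $H$ is holomorphic in $\mathbb C_+$ and continuous up to $\mathbb R$.

Given $z$ and a vector $\xi=(c,a)\in\mathbb C^N\times\mathbb C$, put $f=\Phi\,\Gamma(z)^{-1}(c-\alpha(z)a)+au$. Multiplying out gives
$$\operatorname{Re}\xi^*H(z)\xi=\operatorname{Re}[f|f](z).$$
Hence $\operatorname{Re}H\ge0$ in $\mathbb C_+$. On $\mathbb R$ we get $\operatorname{Re}H=\frac12\Theta^*\Theta$, where $\Theta=(-iG,w)$.

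The matrix $Z=X+2tA$ has entries $\langle x\varphi_k,\varphi_j\rangle$. By (2.1) and $x\Phi\in L^2$, as $z\to i\infty$,
$$\Gamma=\frac iz+\frac{iZ}{z^2}+O(|z|^{-3}),\qquad\alpha=\frac{i\mathbf 1}z+O(|z|^{-2}),\qquad\beta=\frac{i\mathbf 1^*}z+O(|z|^{-2}).$$
Thus
$$H=H_\infty+O(|z|^{-1}),\qquad H_\infty=\begin{pmatrix}-i(z-Z)&-\mathbf 1\\\mathbf 1^*&0\end{pmatrix}.$$

Apply the Herglotz representation to $iH$. Continuity up to $\mathbb R$ shows that its measure is $\Theta^*\Theta\,dx/2\pi$. The expansion shows that this measure is finite and identifies the affine part. So $\Theta\in L^2$ and $H=H_\infty+[\Theta|\Theta]$.

With $S,m,r$ defined from $(w,G)$ as before, the four blocks of this identity read
$$S=i\Gamma^{-1},\qquad m=\Gamma^{-1}\alpha,\qquad r=\beta\Gamma^{-1},\qquad[w|w]=[u|u]-\beta\Gamma^{-1}\alpha. \tag{5.3}$$
In particular $u=w+Gq$ with $q=S^{-1}m=-i\alpha$, and $\|w\|^2=\|u\|^2-N$.

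By (2.5) and (2.8),
$$\Phi_x=\tfrac i2\Phi Y+iu\beta,\qquad\Gamma_x=-\tfrac i2[Y,\Gamma]+i\alpha\beta.$$
Differentiating $G=i\Phi\Gamma^{-1}$ gives $G_x=\frac i2GY-wr$.

It remains to check regularity. The equation for $\Phi_x$ gives $|\partial_x(\Phi^*\Phi)|\lesssim|\Phi|$, because the terms linear in $x$ cancel. So $x\Phi^*\Phi\in H^1$, and $x\Gamma=i+\Pi(x\Phi^*\Phi)\to i$ as $|x|\to\infty$. Therefore $|\Gamma^{-1}|\lesssim\langle x\rangle$.

We have $\alpha,\beta\in H^1$. By (2.1), $x\alpha$ and $x\beta$ are constants plus $L^2$ functions. Hence $r\in L^\infty+L^2$, and
$$\big|\partial_x|G_j|\big|\le|wr|\in L^2+L^1.$$
Since $G\in L^2$, it follows that $G\in L^\infty$. Then $w\in L^\infty$ and $wr\in L^2$, and (3.6) gives $w\in H^1$. By (2.5), $F=G/2t$ satisfies (3.1) at time $t$.

### Step 4: conclusion

Take the pair from Step 3 at time $t_1$. Let $w$ now denote the maximal solution with that initial value, on $[t_1,t_2)$, and evolve $F$ by the waves of $w$. This is a dressing pair, and $t_1$ is regular.

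As long as times remain regular and negative, the dressed solution equals $u$, by Proposition 5 and uniqueness. By (3.2) and simplicity of the eigenvalues, $GS^{-1}=\Phi$ and $S\Gamma=i$ at those times. The identity $S\Gamma=i$ passes to limits in $t<\min(t_2,0)$, and it implies regularity. Since regular times form an open set, all of $[t_1,\min(t_2,0))$ is regular.

Suppose $t_2\le0$. By (3.3),
$$[w|w]=[u|u]-\beta\Gamma^{-1}\alpha=[u^\perp|u^\perp]-[u^\perp|\Phi]\,\Gamma^{-1}[\Phi|u^\perp].$$
Let $t\uparrow t_2$ with $z\in\mathbb C_+$ fixed.

- If $t_2<0$, then (5.3) at time $t_2$ shows that the limit is the Cauchy transform of an $L^1$ density.
- If $t_2=0$, then (5.1) gives $[\Phi|u^\perp]\to0$ and $\Gamma\to-i(X-z)^{-1}$. The limit is the Cauchy transform of the spectral measure of $u^\perp$.

In both cases the limiting measure is atomless and has the same total mass as $|w(t)|^2dx/2\pi$. So the measures converge weakly, and Lemma 4 contradicts maximality.

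Thus $t_2>0$. At $t=0$, (3.1) says that $w(0)/(x-x_j)\in L^2$, so $w(0,x_j)=0$. This proves Theorem 2(ii).

For Theorem 2(iii), one direction is in Proposition 5. If $u$ is chiral, so is its weak limit $w_0$.

If $u(t_1)\in\mathcal S$, integrate
$$\partial_x\big(e^{-i(x-x_j)^2/4t}\varphi_j\big)=ie^{-i(x-x_j)^2/4t}\,u[u|\varphi_j]$$
from $\pm\infty$. This shows that $\varphi_j$ decays rapidly. Repeated use of the same equation gives $\varphi_j\in\mathcal S$. Hence $w(t_1)=u-\Phi\Gamma^{-1}\alpha\in\mathcal S$, and $w_0\in\mathcal S$ by Lemma 3(c). The last assertion of (iii) follows from Proposition 6(4) and Taylor's theorem, since $\zeta_j(0)=0$. ∎

## 6. Comparison with the free flow

**Proposition 7.** Let $s\ge1$, $B\ge1$, $n=\lfloor s\rfloor$ and $\theta_n=1/(2n+6)$. There are $C,\rho_0>0$, depending only on $s$ and $B$, with the following property. Suppose
$$\|w_0\|_{H^s}+\||x|^{-s}w_0\|\le B. \tag{6.1}$$
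Let $w$ be the solution with $w(0)=w_0$, and let $f$ be its wave with $f(0)=w_0/x$. Put $t=-\rho^2$ and $\mathcal F(\rho)=\big(e^{it\partial_x^2}(w_0/x)\big)(0)$. Then for $0<\rho\le\rho_0$ and $|y|\le B\rho^2$,
$$|\mathcal F(\rho)|\le C\rho^{s-3/2},\qquad|f(t,y)-\mathcal F(\rho)|\le C\rho^{s-3/2+\theta_n}.$$

*Proof.* For $0\le k\le n$, let $g_k$ be the wave with $g_k(0)=x^{k-n}w_0$. These waves are bounded in $L^2$. We have $g_n=w$, $g_{n-1}=f$ and $Jg_k=g_{k+1}$ for $k<n$.

Define
$$a_k(z)=\rho^{n-k-s+1/2}g_k(t,\rho z),\qquad z\in\mathbb R.$$
Define $b_k$ in the same way from the free evolution of $g_k(0)$, and put $d_k=a_k-b_k$. With $\mathcal J=z-2i\partial_z$, for $k<n$,
$$b_{k+1}=\mathcal Jb_k,\qquad a_{k+1}=\mathcal Ja_k+\epsilon_ka_n,\qquad\epsilon_k=2t\rho^{n-k-1}[w|g_k](t,\rho z). \tag{6.2}$$
By (2.7), $\epsilon_k=O(\rho)$ on $\Omega=(-1,1)$.

Let $\psi\in C_c^\infty(\Omega)$ with $\|\psi\|_{H^2}\le1$. Since $0\le s-n<1$, scaling gives
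$$|\langle b_0,\psi\rangle|\le\||x|^{-s}w_0\|\,\||z|^{s-n}e^{i\partial_z^2}\psi\|\lesssim1.$$

For $t\le t'\le0$, put $\Psi(t')=e^{i(t'-t)\partial_x^2}\big(\rho^{-1/2}\psi(\cdot/\rho)\big)$. Then
$$\|\Psi\|_\infty\lesssim\rho^{-1/2},\qquad\|\langle x/\rho\rangle\Psi_x\|\lesssim\rho^{-1}.$$
Duhamel's formula gives $\|w(t')-w_0\|\lesssim\rho$. Together with the $H^1$ bound and $w_0(0)=0$, this gives $|w(t',x)|\lesssim\rho^{1/2}+|x|^{1/2}$. Thus $\|\partial_x(\bar w\Psi)\|\lesssim\rho^{-1/2}$. By Duhamel's formula for $g_0$,
$$|\langle d_0,\psi\rangle|\le2\rho^{n-s}\int_t^0\|[w|g_0]\|\,\|\partial_x(\bar w\Psi)\|\,dt'\lesssim\rho^{n-s+3/2}\le\rho^{1/2}.$$
Let $|\cdot|_*$ be the norm of $H^{-n-2}(\Omega)$. Iterating (6.2) gives, for $k\le n$,
$$|b_k|_*\lesssim1,\qquad|d_k|_*\lesssim\rho^{1/2}\big(1+\|a_n\|_{L^2(\Omega)}\big). \tag{6.3}$$

For $a\in H^s(\mathbb R)$ we have
$$\|a\|_{H^1(\Omega)}\lesssim\|a\|_{\dot H^s(\mathbb R)}+|a|_*.$$
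Indeed, the $\dot H^s$ norm controls the high-frequency part in $H^1$. It also controls the $(n+1)$-st derivative of the low-frequency part in $L^2$, and Poincaré's inequality modulo polynomials handles the rest.

By (LE) and scaling, $a_n$ and $b_n$ are bounded in $\dot H^s$. For small $\rho$, (6.3) therefore shows that both are bounded in $H^1(\Omega)$, and that $|d_k|_*\lesssim\rho^{1/2}$. Interpolation gives $\|d_n\|_{L^2(\Omega')}\lesssim\rho^{\theta_n}$ on $\Omega'=(-\frac12,\frac12)$.

The operator $\mathcal J$ is conjugate to $-2i\partial_z$ by a smooth unimodular factor. Hence $\|a\|_{H^1(\Omega')}\lesssim\|\mathcal Ja\|_{L^2(\Omega')}+|a|_*$. With (6.2) this gives
$$\|b_{n-1}\|_{H^1(\Omega')}\lesssim1,\qquad\|d_{n-1}\|_{H^1(\Omega')}\lesssim\rho^{\theta_n}.$$
So $|b_{n-1}(0)|\lesssim1$ and $|a_{n-1}(y/\rho)-b_{n-1}(0)|\lesssim\rho^{\theta_n}+\rho^{1/2}$. Undoing the scaling gives the result. ∎

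**End of the proof of Theorem 2(i).** Translate $x_j$ to $0$ and take $s=1$. Hardy's inequality gives (6.1). The linear functionals $w_0\mapsto\rho^{1/2}\mathcal F(\rho)$ are uniformly bounded on $\{w_0\in H^1:w_0(0)=0\}$. They tend to $0$ on the dense subspace $C_c^\infty(\mathbb R\setminus\{0\})$, hence everywhere.

Thus $f_j(t,y_j)=o(|t|^{-1/4})$. By (4.1), $\zeta_j=o(|t|^{3/4})$, that is, $\lambda_j=o(|t|^{3/2})$. ∎

## 7. Proof of Theorem 1

By Propositions 5 and 6, it suffices to find chiral terminal data with $0<M(w_0)<\varepsilon$ and the required regularity, for which the $\zeta_j(t)$ are nonzero for small $t<0$ and have the stated behaviour.

### (a) Multi-bubbles

Given $a_j\ne0$, there is $w_0\in\mathcal S_+$ with $M(w_0)<\varepsilon$ and
$$w_0=a_j(x-x_j)^{2k_j-1}+O(|x-x_j|^{2k_j})\quad\text{near each }x_j.$$
To see this, note that the finite jets at the $x_j$ of functions in $\{w_0\in\mathcal S_+:M(w_0)<\varepsilon\}$ form a convex balanced subset of a finite-dimensional space. If it were a proper subset, some nontrivial linear combination of the jet functionals would be $L^2$-bounded on $\mathcal S_+$. Such a combination pairs $\hat w_0$ with a nonzero function $\sum_jQ_j(\xi)e^{ix_j\xi}$, where the $Q_j$ are polynomials. No such function lies in $L^2(0,\infty)$.

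The functions $w$ and $F$ are smooth. Fix $j$ and write $k=k_j$. In Taylor series at $(0,x_j)$, give $x-x_j$ weight $1$ and $t$ weight $2$. The *order* of a function is the lowest weight that occurs. A polynomial solution of $\Box h=0$ is determined by its value at $t=0$.

Since $\Box w=2Vw$ with $V$ smooth, the lowest-weight part of $w$ solves $\Box h=0$. So $w$ has order $2k-1$. Then $\Box f_l=2w\partial_x[w|f_l]$ has order at least $2k-1$ for every $l$.

The same argument now shows that $f_l$ has order at least $2k-1$ for $l\ne j$. It also shows that $f_j$ equals the polynomial $-ia_je^{it\partial_x^2}(x-x_j)^{2k-2}$, up to terms of order at least $2k-1$.

Evaluate at $y_j=x_j+O(t)$ and use (4.1). We obtain
$$\zeta_j(t)=-2a_j\frac{(2k-2)!}{(k-1)!}(it)^k+O(|t|^{k+1}).$$
A suitable choice of $a_j$ gives the prescribed $c_j$.

### (b) All powers $\nu>3/2$

From now on $N=1$ and $x_1=p_1=0$. Thus $\zeta_1=-2it\,f(t,y_1)$, with $f$ as in Proposition 7 and $y_1=o(t)$.

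Let $\Sigma=\{z\ne0:-\pi/4\le\arg z\le\pi\}$, and define powers on $\Sigma$ with this argument. Put $\omega(z)=\exp(1-\sqrt{1-iz})$, with the principal root. Then $\omega(0)=1$ and $|\omega(z)|\lesssim e^{-c_0|z|^{1/2}}$ on $\Sigma$, for some $c_0>0$.

Our data have the form $w_0=xh$. Here $h$ is holomorphic near $\Sigma$, satisfies $|h(z)|\lesssim|z|^{-1/2}$ near $0$, and decays rapidly at infinity in $\Sigma$. Such $w_0$ are chiral. Rotating the contour in the free propagator to the line $\mathcal L=e^{-i\pi/4}\mathbb R$ gives
$$|\mathcal F(\rho)|=(4\pi)^{-1/2}\Big|\int_{\mathcal L}e^{-|z|^2/4}h(\rho z)\,dz\Big|. \tag{7.1}$$
For $\beta>-1$ and $a=\beta+i$, put
$$\kappa(\beta)=\int_{\mathcal L}e^{-|z|^2/4}z^a\,dz=e^{-i\pi(a+1)/4}(1+e^{i\pi a})\int_0^\infty e^{-r^2/4}r^a\,dr.$$
The last integral is $2^a$ times Euler's gamma function at $(a+1)/2$. Also $|e^{i\pi a}|=e^{-\pi}$. Hence $\kappa(\beta)\ne0$.

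Take $h(z)=c\,z^{\nu-2+i}\omega(z/\delta)$. Then (6.1) holds, with some $B$, for every $1\le s<\nu-\frac12$. By (7.1) and dominated convergence,
$$|\mathcal F(\rho)|=\big((4\pi)^{-1/2}|c\,\kappa(\nu-2)|+o(1)\big)\rho^{\nu-2}.$$
For $s$ close enough to $\nu-\frac12$, the error in Proposition 7 is $o(\rho^{\nu-2})$. Therefore
$$\lambda_1=\Big(\frac{|c\,\kappa(\nu-2)|^2}{2\pi}+o(1)\Big)|t|^\nu.$$
Choose $c$ to obtain $\ell$, and then $\delta$ so small that $M(w_0)<\varepsilon$. The $H^k$ regularity follows from Proposition 5.

### (c) A super-polynomial rate

We let the local vanishing exponent of $w_0$ increase very slowly to infinity as $x\to0$. Take
$$h(z)=c\,z^i\omega(z)\prod_{l\ge1}\Big(\frac z{z+i\delta_l}\Big)^{\eta_l},\qquad0<\eta_l\le1,\quad0<\delta_1\le\tfrac12,\quad0<\delta_{l+1}\le\tfrac12\delta_l.$$

On $\Sigma$ we have $|z+i\delta|\ge\max(|z|,\delta)/\sqrt2$, and hence
$$\Big|\frac z{z+i\delta}\Big|\le\min\Big(\frac{\sqrt2|z|}\delta,\ 1+\frac{\sqrt2\,\delta}{|z|}\Big).$$
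So the product converges locally uniformly, and every subproduct is bounded on $\Sigma$ by an absolute constant. Fix $c\neq0$ so small that $M(w_0)<\varepsilon$ for all choices of the two sequences.

**Choice of the exponents.** For $\beta\ge0$ put $\theta(\beta)=\theta_{\lfloor\beta\rfloor+2}$. For $a,b,\eta,\eta'\in[0,1]$, consider
$$\mathcal I=\int_{\mathcal L}e^{-|z|^2/4}z^{\beta+i}\Big(\frac z{az+i}\Big)^{\eta}\Big(\frac z{z+ib}\Big)^{\eta'}dz.$$
This integral is continuous in all parameters, and equals $\kappa(\beta)$ when $\eta=\eta'=0$. By compactness, there is a positive nonincreasing function $\bar\eta(\beta)\le\theta(\beta)/4$ such that
$$|\mathcal I|\ge\tfrac12|\kappa(\beta)|\quad\text{whenever }\eta,\eta'\le\bar\eta(\beta). \tag{7.2}$$
Set $\beta_0=0$, $\eta_{k+1}=\bar\eta(\beta_k)$ and $\beta_{k+1}=\beta_k+\eta_{k+1}$. Since $\bar\eta$ is bounded below on bounded sets, $\beta_k\to\infty$.

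**The nonlinear error.** Constants with index $k$ may depend on $k$ and on $\delta_1,\dots,\delta_k$, but not on later $\delta_l$.

For real $x\neq0$ and $j\ge1$,
$$\sum_l\Big|(x\partial_x)^j\log\frac x{x+i\delta_l}\Big|\lesssim_j\sum_l\frac{\delta_l}{|x+i\delta_l|}\lesssim\log(2+1/|x|).$$
On $\mathbb R$ each factor of the product has modulus at most $1$, so the product is at most $C_k|x|^{\beta_k}$. Hence, for all $j,k$,
$$|\partial_x^jw_0(x)|\le C_{j,k}\,|x|^{\beta_k+1-j}\log^j(2+1/|x|)\,e^{-|x|^{1/2}/2}.$$
Thus $w_0\in\mathcal S_+$, and it vanishes to infinite order at $0$.

A dyadic decomposition around $0$ shows that (6.1) holds for $s=\beta_k+\frac32-\frac14\theta(\beta_k)$, with a bound $B_k$. Proposition 7 gives
$$|f(t,y)-\mathcal F(\rho)|\le C_k\,\rho^{\beta_k+\frac34\theta(\beta_k)}\qquad(\rho\le\rho_k,\ |y|\le\rho^2). \tag{7.3}$$

**The main term.** Let $\delta_{k+2}\le\rho\le\delta_{k+1}$, and put $a=\rho/\delta_{k+1}$ and $b=\delta_{k+2}/\rho$. Then
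$$h(\rho z)=\rho^{\beta_k+i}a^{\eta_{k+1}}\,z^{\beta_k+i}\Big(\frac z{az+i}\Big)^{\eta_{k+1}}\Big(\frac z{z+ib}\Big)^{\eta_{k+2}}\,W_k(\rho z)\,T_k(\rho z).$$
Here $W_k(z)=c\,\omega(z)\prod_{l\le k}(z+i\delta_l)^{-\eta_l}$, and $T_k$ is the product of the factors with $l\ge k+3$.

The function $W_k$ is bounded and continuous on $\overline\Sigma$, and $W_k(0)\ne0$. Also
$$|T_k(\rho z)-1|\lesssim\min\Big(1,\frac{\delta_{k+3}}{\delta_{k+2}|z|}\Big).$$
Suppose that $\delta_{k+1}$ and $\delta_{k+3}/\delta_{k+2}$ are small enough in terms of $k,\delta_1,\dots,\delta_k$. Then (7.1), (7.2) and dominated convergence give, with $c_k=(4\pi)^{-1/2}|W_k(0)\kappa(\beta_k)|/4$,
$$|\mathcal F(\rho)|\ge c_k\rho^{\beta_k}a^{\eta_{k+1}}\ge c_k\,\rho^{\beta_k+\frac14\theta(\beta_k)}\qquad(\delta_{k+2}\le\rho\le\delta_{k+1}). \tag{7.4}$$

**Choice of the scales.** Require also that $\delta_{k+1}\le\rho_k$ and $C_k\delta_{k+1}^{\theta(\beta_k)/2}<c_k$. Each $\delta_l$ is subject to finitely many smallness conditions, and these involve only earlier terms. So the sequence can be chosen inductively.

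For the resulting datum, $|y_1(t)|\le|t|$ for small $t$. By (7.3) and (7.4), $f(t,y_1(t))\ne0$ for all small $t<0$. The terminal data are therefore admissible.

Finally, (6.1) holds for every $s$. So Proposition 7 gives $\zeta_1(t)=O(|t|^n)$ for every $n$. ∎
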